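\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cplx}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\us}{u_{\mathrm{s}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{Assumption}{Assumption}[section]

\begin{document}

\begin{center}
{\bf\LARGE Exact invisibility and prescribed far fields\\[6pt] for a finite set of incident plane waves}
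\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\noindent\textbf{Abstract.}
We consider time harmonic acoustic scattering in $\R^d$, $d\ge2$, by a non dissipative isotropic inclusion whose index does not depend on the wavenumber. Given finitely many plane waves, with arbitrary directions and wavenumbers, we prove that any inclusion can be surrounded by a smooth positive coating outside of which all the scattered fields vanish identically. More generally, any finite family of radiating fields which satisfies reciprocity and conservation of energy can be produced in this way. At a single wavenumber, we also show that every smooth medium has arbitrarily small perturbations which leave the scattered fields unchanged outside a small ball. These results are sharp in two respects. The sets of non-scattering directions of non trivial inclusions are exactly the finite symmetric subsets of the sphere, and invisibility at two wavenumbers in a small domain requires a large index.

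\section{Introduction}

Let a penetrable inclusion, described by a real coefficient $\rho$ equal to one outside a bounded set, be placed in a homogeneous acoustic medium. An observer sends plane waves towards it and records the far field patterns of the scattered fields. If all incident directions are available, the data at one wavenumber determine $\rho$ \cite{SyUh,Nach,Bukh}, so that no inclusion is invisible. A particular incident field may still go through without being scattered, and much work has been devoted to showing that this is rare. Corners scatter \cite{BPS}, and so do most other boundary singularities \cite{CaVo,SaSh}. Plane waves are scattered by large classes of inclusions of constant index, even with analytic boundary \cite{HoVo1,HoVo2}. We refer to \cite{CaVoSurvey} for a recent survey and to \cite{CHLX} for non-scattering examples with a contrast in the principal part of the equation.

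Bonnet-Ben Dhia, Chesnel and Nazarov \cite{BCN} studied an observer who uses $N$ incident directions $\theta_1,\dots,\theta_N$ and measures in the directions $-\theta_1,\dots,-\theta_N$. For one given wavenumber and a given domain, they constructed a real $\rho\not\equiv1$ for which the $N\times N$ matrix of measurements is null, provided that the vectors $\theta_m+\theta_n$, $m\le n$, are non zero and distinct. Their fixed point method, also used in \cite{CHS} for impedance tomography, cancels finitely many numbers. It does not reach the forward direction: by the optical theorem, the forward amplitude vanishes only if the whole far field pattern does. Whether this can be achieved was left open in \cite[\S4.3]{BCN}. For a single incident field, one can try to design the field first and read the index from the equation, as in \cite{SaSh} for a real field and in \cite{KHP} through a transport equation for the amplitude. With several fields, this gives a different index for each of them. Exact invisibility is also known for unbounded media with gain and loss \cite{LoMo}. Isotropic radial coatings such as those of \cite{GKLU,AKLL} give approximate invisibility.

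The main result of this article (Proposition \ref{PropMain}) removes the restrictions of \cite{BCN}. The incident directions are arbitrary, the far field patterns vanish on the whole sphere, finitely many wavenumbers are handled by the same index, and the medium in an inner ball can be chosen freely. In fact we determine all the far field patterns that finitely many plane waves can produce. Apart from the possibility of continuing the fields up to the inclusion, the only constraints are reciprocity and conservation of energy. At one wavenumber we also obtain a perturbative statement around any smooth medium (Proposition \ref{PropPert}). Thus finitely many experiments never determine a smooth medium, even locally, in contrast with what happens under finite dimensional a priori information \cite{AlSa,ASS}.

Infinitely many conditions have to be met, and we do this with infinitely many thin shells. In each of them a rapidly oscillating perturbation removes most of the remaining error through its quadratic effect. This way of using oscillations goes back to Nash \cite{Nash}. To make the initial error small, we use controllability on Lie groups \cite{JuSu,Kren}, and we avoid resonances by averaging a fractional power of the resolvent, a device borrowed from the theory of localization \cite{AiMo}.

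The outline is the following. Section \ref{SecSetting} presents the problem and the constraints on the data. In Section \ref{SecSmall} we cancel a small scattered field exactly and deduce the perturbative result. Section \ref{SecCoating} contains the construction of the coating. In Section \ref{SecLimits} we show that the number of directions must be finite and that the perturbative result fails for two wavenumbers, and we list some open questions.

\section{Setting}\label{SecSetting}

Let $d\ge2$, let $r=|x|$, and let $B_R$ be the open ball of radius $R$ centred at the origin. An \emph{index} is a real function $\rho\in L^\infty(\R^d)$ such that $\rho-1$ has compact support. For $k>0$ and $\theta\in\Sph$, the problem
\begin{equation}\label{Pb}
\begin{array}{|l}
\mbox{Find }u=e^{ik\theta\cdot x}+\us\in H^2_{\rm loc}(\R^d)\mbox{ such that}\\[3pt]
\Delta u+k^2\rho\,u=0\quad\mbox{in }\R^d,\\[3pt]
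\displaystyle\lim_{r\to+\infty}r^{\frac{d-1}{2}}(\partial_r\us-ik\us)=0
\end{array}
\end{equation}
has a unique solution, and $\us=e^{ikr}r^{-(d-1)/2}(\us^\infty(x/r)+O(1/r))$, where $\us^\infty$ is the far field pattern \cite{CoKr}. We call $\theta$ a \emph{non-scattering direction} if $\us^\infty\equiv0$. By Rellich's lemma, this means that $\us=0$ outside any ball containing the support of $\rho-1$. We shall use strong unique continuation \cite{Aron}: if $p$ is bounded, a solution of $\Delta u+pu=0$ in a connected open set which vanishes to infinite order at a point is null.

If $u$ and $v$ solve the same equation $\Delta u+pu=0$ in an annulus, their flux
\[
\W(u,v)=\int_{|x|=r}(u\,\partial_rv-v\,\partial_ru)\,d\sigma
\]
does not depend on $r$. It vanishes if they solve the equation in a ball. A real vector space of real solutions is called \emph{flux-free} if $\W$ vanishes identically on it. A radiating solution $v$ of $\Delta v+k^2v=0$ outside a ball has the far field pattern $v^\infty(\theta)=c_{d,k}\W(v,e^{-ik\theta\cdot x})$, where $c_{d,k}$ is a non zero constant; for instance $c_{2,k}=e^{i\pi/4}/\sqrt{8\pi k}$ and $c_{3,k}=1/(4\pi)$.

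Consider distinct pairs $(k_n,\theta_n)$, $n=1,\dots,N$. Let $v_n$ be a radiating solution at wavenumber $k_n$, with far field pattern $F_n$, and set $u_n=e^{ik_n\theta_n\cdot x}+v_n$. Suppose that $k_m=k_n=k$. Using the radiation condition, we find that the equalities $\W(u_n,u_m)=0$ and $\W(u_n,\overline{u_m})=0$ read
\begin{equation}\label{Relations}
F_n(-\theta_m)=F_m(-\theta_n),\qquad
c_{d,k}^{-1}F_n(\theta_m)-\overline{c_{d,k}^{-1}F_m(\theta_n)}=2ik\int_{\Sph}F_n\overline{F_m}\,d\sigma .
\end{equation}
These are reciprocity and conservation of energy. They hold for all such $m,n$ exactly when, for each $k$, the real and imaginary parts of the $u_n$ with $k_n=k$ span a flux-free space. In particular, they are necessary for the $u_n$ to be the total fields of an index. We prove in Section \ref{SecCoating} that they are sufficient.

\section{Cancelling a small scattered field}\label{SecSmall}

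In this section, $\K\subset(0,+\infty)$ is a finite set and $q$ is a smooth real function on $\{1/2\le|x|\le1\}$. We set $L=\Delta+q$ and $L_k=L+k^2$. For $j\ge2$, define
\[
r_j=1-1/j,\qquad S_j=\{r_j<|x|<r_{j+1}\}.
\]
Let $S_j'\subset S_j''$ be the closed annuli with the same middle sphere as $S_j$ and with one quarter and one half of its width.

A function $f$ depending on $j$ is \emph{tame}, with exponent $c$, if $\|f\|_{C^s(S_j'')}\le C_s\,j^{c(s+1)}$ for all $s\ge0$. Tameness is preserved by sums, products and derivatives, and by inverses and square roots of functions bounded below by a power of $j$. A differential operator is tame if its order is bounded and its coefficients are tame. In the statements below, $j$ is large, and all thresholds and bounds depend only on $q$, $\K$ and the bounds assumed on the data. A quantity is \emph{rapidly decreasing} if it is $O(j^{-s})$ for every $s$. Integration by parts shows that
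\begin{equation}\label{Osc}
\int f\,e^{i\Xi\cdot x}\,dx\quad\mbox{is rapidly decreasing when }|\Xi|\ge j^{c+1}/2,
\end{equation}
if $f\in C_c^\infty(S_j'')$ is a fixed power of $j$ times a product of derivatives of tame functions of exponent $c$.

We call a differential operator \emph{symmetric} if it has real coefficients and is formally self-adjoint. The order of such an operator is even. Finally, for a column $U=(u_1,\dots,u_M)^\top$ of real functions, we set
\[
\Gamma_m(U)=\sum_{|\alpha|\le m}\partial^\alpha U\,(\partial^\alpha U)^\top .
\]

\subsection{Oscillating perturbations in a thin shell}

We first write a source term as a symmetric operator applied to $U$.

\begin{lemma}\label{LemOp}
Let $U$ and $F$ be tame with values in $\R^M$. Assume that $\Gamma_m(U)\ge C_0^{-1}\mathrm{Id}$ on $S_j''$, that $F$ is supported in $S_j'$, and that $\int(F_iu_l-F_lu_i)\,dx=0$ for all $i,l$. Then there is a tame symmetric operator $P$ of order at most $2m$, with coefficients supported in $S_j'$, such that $Pu_i=F_i$ for all $i$.
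\end{lemma}

\begin{proof}
The operators $T_i=\sum_{|\alpha|\le m}(\Gamma_m(U)^{-1}\partial^\alpha U)_i\,\partial^\alpha$ are tame, and $T_iu_l$ equals $1$ if $i=l$ and $0$ otherwise. Write $F_iu_l=\Sigma_{il}+f_{il}$ with $\Sigma$ symmetric and $f$ antisymmetric. Each $f_{il}$ has integral zero, so it is the divergence of a tame field $X_{il}$ supported in $S'_j$. Indeed, drop the indices and use polar coordinates $x=r\omega$. Put $\bar f(\omega)=\int f(s\omega)s^{d-1}ds$ and solve $\Delta_{\Sph}g=\bar f$ with $g$ of mean zero. With a rescaled bump $\psi$ of integral one supported in the radial range of $S_j'$, we can take
\[
X=\psi(r)r^{2-d}\nabla_{\Sph}g+r^{1-d}\Big(\int_0^r\big(f(s\omega)s^{d-1}-\psi(s)\bar f(\omega)\big)ds\Big)\omega .
\]
Define $P$ by the symmetric bilinear form
\[
\int wPu=\int\sum_iF_i(w\,T_iu+u\,T_iw)-\sum_{i,l}\Sigma_{il}\,T_iw\,T_lu+\sum_{i,l}X_{il}\cdot(T_lu\,\nabla T_iw+T_lw\,\nabla T_iu).
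\]
Its order is at most $2m+1$, hence at most $2m$. For $u=u_l$, the right hand side equals
\[
\int F_lw+\sum_i\int(F_iu_l-\Sigma_{il}-\mathrm{div}\,X_{il})\,T_iw=\int F_lw.\qedhere
\]
\end{proof}

Next we show that an oscillating potential imitates any symmetric operator, up to a non negative radial potential which depends on $k$. Given an integer $\ell_0$, fix radial cut-off functions $\chi_0,\dots,\chi_{\ell_0}\in C_c^\infty(S_j'')$ with values in $[0,1]$, obtained by rescaling fixed profiles. We require that $\chi_{\ell_0}=1$ on $S_j'$ and that $\chi_{\ell-1}=1$ on the support of $\chi_\ell$.

\begin{lemma}\label{LemOsc}
Let $P$ be a tame symmetric operator of order at most $2\ell_0$, with coefficients supported in $S_j'$, and fix tame bounds for two functions $u,w$. There are exponents $c_0,\dots,c_{\ell_0}$, depending only on the bounds, and a tame real $h\in C_c^\infty(S_j'')$ with the following properties. For every $k\in\K$ and all real solutions of $L_ku=L_kw=0$ in $S_j$ obeying these bounds, $\int huw$ is rapidly decreasing. Moreover, there is $v\in C_c^\infty(S_j'')$ such that
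\[
\|h\|_\infty\|L_kv+hu\|_\infty+\Big|\int hvw-\int wPu-\sum_{\ell=0}^{\ell_0}j^{c_\ell}k^{2\ell}\int\chi_\ell^2uw\Big|\le Cj^{-3}.
\]
\end{lemma}

\begin{proof}
\emph{One oscillation.} Let $\xi\in\Sph$ and $D=2i\xi\cdot\nabla$. Set $\sR_{-1}=0$, $\sR_0=\mathrm{Id}$ and $\sR_t=D\sR_{t-1}+L_k\sR_{t-2}$. Thus $\sR_t$ is the sum of all words of total weight $t$ in $D$ (weight one) and $L_k$ (weight two). It is purely imaginary for odd $t$ and symmetric for even $t$. We have
\[
L_k(e^{i\lambda\xi\cdot x}f)=-\lambda^2e^{i\lambda\xi\cdot x}(1-\lambda^{-1}D-\lambda^{-2}L_k)f .
\]
Hence, for a real $A\in C_c^\infty(S_j'')$, an integer $t_*$ and $\lambda\ge1$, the function
\[
v_A=\mathrm{Re}\Big(e^{i\lambda\xi\cdot x}\sum_{t=0}^{t_*}\lambda^{-2-t}\sR_t(Au)\Big)
\]
satisfies
\begin{equation}\label{WKB}
\|L_kv_A+Au\cos(\lambda\xi\cdot x)\|_\infty\le C_{t_*}\lambda^{-t_*-1}\|Au\|_{C^{t_*+2}}.
\end{equation}
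Up to integrals of the form \eqref{Osc} with $\Xi=2\lambda\xi$, we also have
\begin{equation}\label{Self}
\int A\cos(\lambda\xi\cdot x)\,v_Aw=\frac12\sum_{2t\le t_*}\lambda^{-2-2t}Q_t(A),\qquad Q_t(A):=\int Aw\,\sR_{2t}(Au).
\end{equation}

For any differential operator $B$, there holds $L_kBu=[L,B]u$, and $[L,B]$ has order at most one more than $B$. Therefore $\sR_t(Au)=\tilde\sR_tu$, where $\tilde\sR_{-1}=0$, $\tilde\sR_0=A$ and $\tilde\sR_t=D\tilde\sR_{t-1}+[L,\tilde\sR_{t-2}]$. The operator $\tilde\sR_t$ does not depend on $k$, and it equals $AD^t$ plus terms of order less than $t$. Since $Q_t(A)$ is symmetric in $(u,w)$, we obtain
\[
Q_t(A)=\int w\,B_t(A)u,
\]
where $B_t(A)$ is the symmetric part of $A\tilde\sR_{2t}$. This operator does not depend on $k$, and its principal symbol is $4^tA^2(\xi\cdot\eta)^{2t}$. Similarly, $Z_\ell=\frac12(\chi_\ell^2(-L)^\ell+(-L)^\ell\chi_\ell^2)$ has principal symbol $\chi_\ell^2|\eta|^{2\ell}$ and satisfies $\int wZ_\ell u=k^{2\ell}\int\chi_\ell^2uw$.

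\medskip
\emph{Directions.} The polynomials $(\xi\cdot\eta)^{2\ell}$, $\xi\in\Sph$, span the homogeneous polynomials of degree $2\ell$ in $\eta$, and $|\eta|^{2\ell}$ is a positive multiple of their mean. So a non zero linear functional which is non negative on all of them is positive at $|\eta|^{2\ell}$. This shows that $|\eta|^{2\ell}$ is interior to the convex cone they generate. Consequently, there is a finite spanning family $(\xi_\nu\cdot\eta)^{2\ell}$, $\nu\in I_\ell$, and there are weights $\gamma_\nu>0$, such that $\sum_{\nu\in I_\ell}\gamma_\nu(\xi_\nu\cdot\eta)^{2\ell}=|\eta|^{2\ell}$. We take the sets $I_\ell$ disjoint.

\medskip
\emph{Descending induction.} Start from $P_{\ell_0}=P$. Suppose that $P_\ell$ is tame and symmetric, of order at most $2\ell$, with coefficients supported in $\{\chi_\ell=1\}$. Write its symbol of degree $2\ell$ as $\sum_{\nu\in I_\ell}b_\nu(x)(\xi_\nu\cdot\eta)^{2\ell}$, with tame real $b_\nu$ supported in $\{\chi_\ell=1\}$. Choose $c_\ell$ such that $|b_\nu|\le\gamma_\nu j^{c_\ell}/2$, and set
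\[
A_\nu=2^{1/2-\ell}\chi_\ell\,(\gamma_\nu j^{c_\ell}+b_\nu)^{1/2}.
\]
Let $c\ge1$ be a common exponent for $u$, $w$ and all the amplitudes $A_\nu$ defined so far. For $\nu\in I_\ell$, put $\lambda_\nu=j^{N_\nu}$. Here the integers $N_\nu\ge c(\ell+3)+2$ are distinct and larger than those chosen at the previous levels. Define
\[
P_{\ell-1}=P_\ell+j^{c_\ell}Z_\ell-\frac12\sum_{\nu\in I_\ell}\sum_{t=0}^{\ell}\lambda_\nu^{2\ell-2t}B_t(A_\nu),
\]
where $B_t(A_\nu)$ is built with $\xi_\nu$. The symbols of degree $2\ell$ cancel. Thus $P_{\ell-1}$ is tame and symmetric, of order at most $2\ell-2$, with coefficients supported in the support of $\chi_\ell$. At the last level we get $P_{-1}=0$.

\medskip
\emph{Conclusion.} Take
\[
h=\sum_\ell\sum_{\nu\in I_\ell}\lambda_\nu^{\ell+1}A_\nu\cos(\lambda_\nu\xi_\nu\cdot x),\qquad v=\sum_\ell\sum_{\nu\in I_\ell}\lambda_\nu^{\ell+1}v_{A_\nu}.
\]
The function $h$ is tame, and $\int huw$ is rapidly decreasing by \eqref{Osc}. Since $N_\nu\ge c+1$, estimate \eqref{WKB} gives the bound on $L_kv+hu$ for a large fixed $t_*\ge2\ell_0$. In $\int hvw$, the terms with two different indices are rapidly decreasing, because $|\lambda_\nu\xi_\nu\pm\lambda_{\nu'}\xi_{\nu'}|\ge\frac12\max(\lambda_\nu,\lambda_{\nu'})$. The other terms are given by \eqref{Self}. Those with $t>\ell$ are $O(\lambda_\nu^{2\ell-2t}j^{c(2t+4)})=O(j^{-3})$. Those with $t\le\ell$ add up to $\int w\,(P+\sum_\ell j^{c_\ell}Z_\ell)u$, by the definition of the $P_\ell$.
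\end{proof}

\subsection{Iteration over the shells}

Let $1<R\le2$ and $\Om_j=\{r_j<|x|<R\}$. A real $p\in L^\infty(B_R)$ is \emph{non resonant} if the Dirichlet problem for $\Delta+p$ in $B_R$ is uniquely solvable. We then write $G_p=(-\Delta-p)^{-1}$, and we denote by $\|G_p\|_j$ the norm of its compression to $L^2(\Om_j)$. For $U\in H^2(\Om_j)$, we let $U[p]$ be the solution of $\Delta u+pu=0$ in $B_R$ which has the same trace as $U$ on $\partial B_R$. If $e$ is real, supported in $\overline{\Om_j}$, and $\|e\|_\infty\|G_p\|_j\le1/2$, then $p+e$ is non resonant and
\begin{equation}\label{Born}
\|G_{p+e}\|_j\le2\|G_p\|_j,\qquad U[p+e]=\sum_{t\ge0}(G_p\,e)^tU[p]\quad\mbox{in }L^2(\Om_j).
\end{equation}

Fix integers $m$ and $M_k$, $k\in\K$, and a constant $C_0$. We say that $U_k\in H^2(\Om_j,\R^{M_k})$ is \emph{admissible for $p_k$ in $\Om_j$} if $\Delta U_k+p_kU_k=0$ in $\Om_j$, its components span a flux-free space, and
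\[
\|U_k\|_{L^2(\Om_j)}\le C_0,\qquad \Gamma_m(U_k)\ge C_0^{-1}\mathrm{Id}\quad\mbox{in }\{r_j<|x|<1\}.
\]
Put $\ell_0=m+2(\#\K-1)$ and
\[
V_{k,j}=\sum_{\ell=0}^{\ell_0}j^{c_\ell}k^{2\ell+4}\chi_\ell^2\in C_c^\infty(S_j).
\]
We describe one step of the iteration, for $j$ large and $0<\delta\le j^{-c_*}$. The exponents $c_\ell$, and after them $c_*$, are fixed during the step. Until then, we only use that the coefficients of the $\chi_\ell^2$ in $\delta V_{k,j}$ are at most $j^{-2}$. This will hold whatever the $c_\ell$, once $c_*$ is large.

Let $\beta\in\{0,1\}$. Suppose that for each $k\in\K$ we have a non resonant $p_k$ and an admissible $U_k$ such that
\begin{equation}\label{HypStep}
p_k=q+k^2+\beta\delta V_{k,j}\ \mbox{ in }S_j,\qquad\|G_{p_k}\|_j\le2j,\qquad\|U_k[p_k]-U_k\|_{L^2(\Om_j)}\le\delta .
\end{equation}
The error $Z_k=U_k[p_k]-U_k$ solves $(\Delta+p_k)Z_k=0$ in $\Om_j$ and vanishes on $\partial B_R$. By interior elliptic estimates on balls of radius comparable to $j^{-2}$, both $U_k$ and $Z_k/\delta$ are tame. Let $\zeta$ be a rescaled radial cut-off function which goes from $0$ inside to $1$ outside across $S_j'$. Then $F_k=\delta^{-1}(\Delta+p_k)(\zeta Z_k)$ is tame and supported in $S_j'$, and
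\begin{equation}\label{Source}
\delta\,G_{p_k}F_k=-\zeta Z_k .
\end{equation}
Dropping the index $k$, Green's formula gives
\[
\delta\int(F_iu_l-F_lu_i)=\int_{\partial B_R}(u_l\,\partial_rZ_i-u_i\,\partial_rZ_l)=\W(u_l[p],u_i[p])-\W(u_l,u_i)=0 .
\]
Lemma \ref{LemOp} provides operators $P_k$ with $P_kU_k=F_k$. Let $\pi_k$ be the Lagrange polynomial equal to $1$ at $k^2$ and to $0$ at the other squared wavenumbers, and set
\[
P=\sum_{k\in\K}k^{-4}\,\pi_k(-L)\,P_k\,\pi_k(-L).
\]
This operator is tame and symmetric, of order at most $2\ell_0$. It satisfies $k^4\int wPu=\int wP_ku$ whenever $L_ku=L_kw=0$ in $S_j$.

Put $p_k^0=p_k-\beta\delta V_{k,j}$. By \eqref{Born}, $\|G_{p_k^0}\|_j\le4j$. Let $u_i$ be a component of $U_k$, let $g\in L^2(\Om_{j+1})$ be real with norm one, and set $u=u_i[p_k^0]$ and $w=G_{p_k^0}g$. These two functions solve $L_ku=L_kw=0$ in $S_j$, with $L^2$ norms $O(j)$, so they are tame. None of the tame bounds obtained so far depends on the $c_\ell$. We now apply Lemma \ref{LemOsc}, which fixes the $c_\ell$ and gives a function $h_j$, and we define
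\[
p_k'=p_k+\delta^{1/2}k^2h_j-\delta V_{k,j}.
\]
For $c_*$ large, we can expand both $u_i[p_k']$ and $u_i[p_k]$ around $p_k^0$ by \eqref{Born}. This yields
\[
\int(u_i[p_k']-u_i[p_k])\,g=\delta^{1/2}k^2\!\int h_juw+\delta\Big(k^4\!\int h_j\,G_{p_k^0}(h_ju)\,w-\int V_{k,j}uw\Big)+O(\delta^{3/2}j^c),
\]
with $c$ independent of $c_*$. The first integral on the right is rapidly decreasing. With $v$ from Lemma \ref{LemOsc}, we have $G_{p_k^0}(h_ju)=v+G_{p_k^0}(L_kv+h_ju)$. Hence the bracket equals $\int wP_ku+O(1/j)$. Next, $u-u_i$ and $w-G_{p_k}g$ are $O(\delta j^c)$ in $L^2(\Om_j)$. Using the symmetry of $P_k$ and of $G_{p_k}$, we get
\[
\int wP_ku=\int wF_{k,i}+O(\delta j^c)=\int g\,G_{p_k}F_{k,i}+O(\delta j^c).
\]
By \eqref{Source}, the change in the field thus cancels $Z_k$ in $\Om_{j+1}$ at leading order. Fixing $c_*$ large enough, we arrive at
\begin{equation}\label{Step}
\|U_k[p_k']-U_k\|_{L^2(\Om_{j+1})}\le C\delta/j+\omega_j\delta^{1/2}.
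\end{equation}
The sequence $\omega_j$ is rapidly decreasing. Like $C$, the exponents and the tame bounds on $h_j$, it depends only on $q$, $\K$, $m$, the $M_k$ and $C_0$.

We can now choose the sizes of the errors. Set
\[
\delta_j=\max_{i\le j}\,2^{i-j}\max(e^{-\sqrt i},\,i^2\omega_i^2),\qquad V_k^J=\sum_{j\ge J}\delta_jV_{k,j},
\]
where the maximum runs over the indices $i$ for which the step is valid. The sequence $\delta_j$ is rapidly decreasing, $\delta_j\ge e^{-\sqrt j}$, and $\delta_{j+1}\ge\delta_j/2$. For $j$ large, we have $\delta_j\le j^{-c_*}$, and the right hand side of \eqref{Step} with $\delta=\delta_j$ is at most $\delta_j/2\le\delta_{j+1}$. The functions $V_k^J$ are smooth, radial and known in advance. This leads to the following hypothesis.

\begin{Assumption}\label{Ass}
We have $1<R\le2$ and $\beta\in\{0,1\}$. For each $k\in\K$, the potential $p_k$ is non resonant and equals $q+k^2+\beta V_k^J$ in $\{r_J<|x|<1\}$, the function $U_k$ is admissible for $p_k$ in $\Om_J$, and
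\[
\|G_{p_k}\|_J\le J,\qquad\|U_k[p_k]-U_k\|_{L^2(\Om_J)}\le\delta_J .
\]
\end{Assumption}

Under this assumption, perform the step for $j=J,J+1,\dots$ with $\delta=\delta_j$. Step $j$ changes the potential only in $S_j$, by a rapidly decreasing amount. For $J$ large, the total change is always at most $1/(2J)$ in $L^\infty$. So \eqref{Born} gives the resolvent bound in \eqref{HypStep} at every stage, and \eqref{Step} gives the error bound. The series $h=\sum_{j\ge J}\delta_j^{1/2}h_j$ converges in every $C^s$. Passing to the limit in \eqref{Born}, we obtain the following result.

\begin{proposition}\label{PropExact}
Given $q$, $\K$, $m$, $(M_k)$ and $C_0$, there is $J_0$ with the following property. If Assumption \ref{Ass} holds with $J\ge J_0$, there is a real $h\in C^\infty(\R^d)$, supported in $\{r_J\le|x|\le1\}$ and independent of $k$, such that
\[
U_k[p_k+k^2h-V_k^J]=U_k\quad\mbox{in }\{1<|x|<R\},\qquad k\in\K .
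\]
Moreover $\|h\|_{C^s}+\|V_k^J\|_{C^s}\le C_sJ^{-2}$ for all $s$.
\end{proposition}

With one wavenumber, the term $V_k^J$ is an acceptable perturbation of the index and we take $\beta=0$. With several wavenumbers it is not, and we shall take $\beta=1$ so that it disappears from the final potential.

\subsection{One wavenumber and a smooth medium}

\begin{proposition}\label{PropPert}
Let $\rho_0$ be an index which is smooth in a ball $B$, let $k>0$ and let $\theta_1,\dots,\theta_N\in\Sph$. For all $s$ and $\eps>0$, there is a real $\mu\in C_c^\infty(B)$ with $0<\|\mu\|_{C^s}\le\eps$ such that, for each $\theta_n$, the solutions of \eqref{Pb} for $\rho_0$ and for $\rho_0+\mu$ coincide outside $B$.
\end{proposition}

\begin{proof}
Take a small ball inside $B$ and map it onto $B_2$ by a translation and a dilation. We may then assume that $\overline{B_2}\subset B$ and that $k^2\rho_0$ is non resonant in $B_2$. Let $U$ be a basis of the real span of the real and imaginary parts of the total fields. This space is flux-free. By strong unique continuation, at each point the derivatives of $U$ up to some finite order span $\R^M$. By compactness, $U$ is admissible in every $\Om_J$, for some fixed $m$ and $C_0$.

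We use Proposition \ref{PropExact} with $\K=\{k\}$, $q=k^2(\rho_0-1)$, $R=2$ and $\beta=0$. Fix $J$ large, and then a non zero real $\mu_0\in C_c^\infty(B_{1/2})$ so small that $p=k^2(\rho_0+\mu_0)$ satisfies Assumption \ref{Ass}. The function $\mu=\mu_0+h-k^{-2}V_k^J$ is as small as we wish, and it equals $\mu_0$ in $B_{1/2}$. The new solutions in $B_2$ match the old ones outside $B_1$, so they extend to solutions of \eqref{Pb}.
\end{proof}

\begin{remark}
The argument is local and applies to any finite family of solutions of $\Delta u+pu=0$ with $p$ smooth and real. Let $\gamma>0$ be a smooth conductivity and let $u_1,\dots,u_N$ solve $\mathrm{div}(\gamma\nabla u)=0$. Apply it to $p=-\gamma^{-1/2}\Delta\gamma^{1/2}$ and to the solutions $\gamma^{1/2}$ and $\gamma^{1/2}u_n$. The perturbation of $\gamma^{1/2}$ remains positive, and its square is a smooth conductivity $\tilde\gamma\ne\gamma$ with the same $N$ pairs of Cauchy data. Thus finitely many boundary measurements never determine a smooth conductivity.
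\end{remark}

\section{Far field invisibility for an arbitrary inclusion}\label{SecCoating}

Fix $0<a<b$, a real $\rho_0\in L^\infty(B_a)$ and a finite set $\K$ of wavenumbers. For $k\in\K$, let $E_k\neq\{0\}$ be a finite dimensional flux-free space of real solutions of $\Delta u+k^2u=0$ in $\{|x|>a\}$. We look for a coating of $B_a$ such that all these functions are the exterior parts of solutions in $\R^d$. After a dilation, we may assume that $a<1<b$. The coating has three parts: a radial inner part which screens $\rho_0$, the correction of Section \ref{SecSmall} with $q=0$ and $\beta=1$, and a thin outer layer of large index.

\subsection{Construction of the coating}

If $p$ is radial and $Y$ is a spherical harmonic of degree $l$, the function $r^{1-d/2}z(\log r)Y(x/r)$ solves $\Delta u+pu=0$ if and only if
\begin{equation}\label{ODE}
z''(s)=(\kappa_l^2-e^{2s}p)\,z(s),\qquad\kappa_l=l+d/2-1 .
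\end{equation}
Apply Gronwall's lemma to $((1+\kappa_l)z,z')$. It shows that the transfer matrix of \eqref{ODE} over an interval of length $\sigma\le1$ is $O((1+l)e^{\sigma l})$, uniformly when $e^{2s}p$ is bounded in $L^1$. The elements of $E_k$ are real analytic. Hence there is $\gamma\in(0,1)$ such that the components of degree $l$ of their Cauchy data, on the spheres close to $\Sph$, are $O(e^{-4\gamma l})$. All the Cauchy problems below can therefore be solved degree by degree in $\{|\log r|\le\gamma\}$. Limits are justified by dominated convergence, followed by interior elliptic regularity.

\medskip
\noindent\textbf{A reference family with zero trace.} Choose a basis $u_1,\dots,u_{M_k}$ of $E_k$ such that the traces on $\Sph$ of $u_1,\dots,u_{M'_k}$ are independent and the other traces vanish. Put
\[
g_i=u_i|_{\Sph}\quad(i\le M_k'),\qquad g_i=\partial_ru_i|_{\Sph}\quad(i>M_k').
\]
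The second group is independent by uniqueness for the Cauchy problem. It is orthogonal to the first because $E_k$ is flux-free. So the $g_i$ are independent.

Let $U_k^\star$ be the solution of the Helmholtz equation near $\Sph$ with Cauchy data $(0,g_i)_i$. Its components are analytic and independent. Hence there are $m$ and $C_0$ such that $\Gamma_m(U_k^\star)\ge2C_0^{-1}\mathrm{Id}$ and $\|U_k^\star\|_{L^2}\le C_0/2$ on a fixed annulus around $\Sph$. These constants determine $\delta_j$, $V_k^J$ and $J_0$ in Section \ref{SecSmall}. For $J$ large, set
\[
R=1+1/J,\qquad p_k^\sharp=k^2+V_k^J,
\]
and let $U_k^\sharp$ be the solution for the radial potential $p_k^\sharp$ with the same Cauchy data as $U_k^\star$. As $J\to\infty$, $U_k^\sharp$ tends to $U_k^\star$ in $C^\infty$ near $\Sph$. It is therefore admissible in $\Om_J$, with strict inequalities.

\medskip
\noindent\textbf{The inner part.} Let $\phi_{k,l}$ be a non zero real radial profile of degree $l$ for $p_k^\sharp$. We take it to vanish at $r=1$ if $l\le J$, and to be regular at the origin if $l>J$. For $f\in L^2(\Om_J)$, extended by zero, define $w=\G_kf$ by the problem
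\[
\begin{array}{|l}
-(\Delta+p_k^\sharp)w=f\ \mbox{ in }B_R\setminus\{0\},\qquad w=0\ \mbox{ on }\partial B_R,\\[3pt]
\mbox{for }r<r_J,\mbox{ each component of }w\mbox{ of degree }l\mbox{ is a multiple of }\phi_{k,l}.
\end{array}
\]
We claim that this is well posed and that $\|\G_k\|_J\le1$ for $J$ large. On the degrees $l>J$, this is the Dirichlet problem in $B_R$, and $-\Delta-p_k^\sharp\ge J^2/R^2-C$. For $l\le J$, the range of $s=\log r$ in $\Om_J$ has length $O(1/J)$, and the coefficient in \eqref{ODE} lies between $-C$ and $CJ^2$. The solutions with data $(0,1)$ at $s=0$ and at $s=\log R$ are thus $O(1/J)$ on this range. Their Wronskian is the value of the first one at $\log R$, which is at least $c/J$ by Sturm comparison. So the Green's function is $O(1/J)$, and the claim follows.

Let $\zeta$ be a radial cut-off function which vanishes in $B_1$, equals $1$ near $\partial B_R$ and satisfies $|\nabla^s\zeta|\le C_sJ^s$. Put $f_k=(\Delta+p_k^\sharp)(\zeta U_k^\sharp)$. If $p_k$ is non resonant and equals $p_k^\sharp$ in $\Om_J$, then $U_k^\sharp[p_k]=\zeta U_k^\sharp+G_{p_k}f_k$. The functions $\zeta U_k^\sharp+\G_kf_k$ and $U_k^\sharp$ have the same components of degree $l\le J$. Indeed, these are multiples of $\phi_{k,l}$ which agree at $r=R$, where $\phi_{k,l}\ne0$. The components of degree $l>J$ of $U_k^\sharp$ have total norm $O(e^{-\gamma J})$ in $H^1(\Om_J)$. Consequently,
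\[
\|\zeta U_k^\sharp+\G_kf_k-U_k^\sharp\|_{L^2(\Om_J)}\le CJ^2e^{-\gamma J}<\tfrac12e^{-\sqrt J}\le\tfrac12\delta_J
\]
for $J$ large. We now fix $J\ge J_0$ so large that all of the above holds, that $r_J>a$, and that the correction $h$ of Proposition \ref{PropExact} satisfies $|h|\le1/2$.

Lemma \ref{LemScreen} below provides a smooth radial $\mu_1\ge0$, compactly supported in $\{a<r<r_J\}$, such that the potentials
\begin{equation}\label{DefP}
p_k=k^2\rho_0\ \mbox{ in }B_a,\qquad p_k=p_k^\sharp+k^2\mu_1\ \mbox{ in }B_R\setminus B_a
\end{equation}
are non resonant, with $\|G_{p_k}-\G_k\|_J$ as small as we wish. We fix $\mu_1$ so that
\begin{equation}\label{Strict}
\|G_{p_k}\|_J\le2,\qquad\|U_k^\sharp[p_k]-U_k^\sharp\|_{L^2(\Om_J)}<\delta_J,\qquad k\in\K .
\end{equation}

\medskip
\noindent\textbf{The outer layer.} Let $\psi_\eps\in C_c^\infty(1,1+\eps)$ be non negative with integral one, and let $\Lambda>0$. Continue each $u_i$ inwards, from $r=1+\eps$ to $r=1$, as a solution for the index $1+\Lambda\psi_\eps(r)$. As $\eps\to0$, its Cauchy data on $\Sph$ tend to $(u_i,\partial_ru_i+\Lambda k^2u_i)$. Divide the first $M_k'$ functions by $\Lambda k^2$. Letting $\eps\to0$ and then $\Lambda\to\infty$, the data tend to $(0,g_i)$.

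Let $U_k$ be the solution near $\Sph$, for the potential $p_k^\sharp$, with these Cauchy data. Continuation preserves fluxes, so its components span a flux-free space. In the limit above, $U_k$ tends to $U_k^\sharp$ in $C^\infty(\overline{\Om_J})$. In view of \eqref{Strict}, we can fix $\Lambda$, and then $\eps<b-1$, so that $(p_k,U_k)$ satisfies Assumption \ref{Ass} with $\beta=1$.

Proposition \ref{PropExact} gives $h$, and solutions in $B_1$ for the potential $p_k+k^2h-V_k^J$ whose Cauchy data on $\Sph$ are those of $U_k$. This potential equals $k^2(1+\mu_1+h)$ in $B_1\setminus B_a$. We glue these solutions to the functions continued through the outer layer, and we set $\mu=\mu_1+h+\Lambda\psi_\eps$. We have proved the following statement.

\begin{proposition}\label{PropGeneral}
Let $0<a<b$, let $\rho_0\in L^\infty(B_a)$ be real, and let $\K\subset(0,+\infty)$ be finite. For $k\in\K$, let $E_k$ be a finite dimensional flux-free space of real solutions of $\Delta u+k^2u=0$ in $\{|x|>a\}$. There is a real $\mu\in C_c^\infty(\{a<|x|<b\})$, $\mu\ge-1/2$, such that the index
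\begin{equation}\label{DefRho}
\rho=\rho_0\ \mbox{ in }B_a,\qquad\rho=1+\mu\ \mbox{ in }\R^d\setminus B_a
\end{equation}
has the following property. For every $k\in\K$, each element of $E_k$ coincides outside $B_b$ with a solution of $\Delta u+k^2\rho\,u=0$ in $\R^d$.
\end{proposition}

Apply this to the spaces spanned by the real and imaginary parts of the functions $u_n$ of Section \ref{SecSetting}. By uniqueness for \eqref{Pb}, we obtain the main result.

\begin{proposition}\label{PropMain}
Let $d\ge2$, let $(k_n,\theta_n)\in(0,+\infty)\times\Sph$, $n=1,\dots,N$, be distinct pairs, let $0<a<b$, and let $\rho_0\in L^\infty(B_a)$ be real.
\begin{enumerate}
\item[(i)] There is an index $\rho$ of the form \eqref{DefRho}, with $\mu\in C_c^\infty(\{a<|x|<b\})$ and $\mu\ge-1/2$, for which the scattered fields of all the waves $e^{ik_n\theta_n\cdot x}$ vanish identically outside $B_b$.
\item[(ii)] More generally, let $v_n$ be radiating solutions of $\Delta v_n+k_n^2v_n=0$ in $\{|x|>a\}$. There is such an index whose scattered fields equal $v_1,\dots,v_N$ outside $B_b$ if and only if the far field patterns $F_n$ of the $v_n$ satisfy \eqref{Relations} whenever $k_m=k_n$.
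\end{enumerate}
\end{proposition}

\begin{remark}
Every non empty open set contains a ball, and we may take $\rho_0=2$. So every domain supports a non trivial positive index for which the relative scattering matrix of \cite{BCN} is null. This holds for any finite set of directions, and simultaneously at any finite set of wavenumbers.
\end{remark}

\subsection{Radial coatings}

It remains to construct $\mu_1$. We start by showing that finitely many radial equations can be controlled by a single non negative contrast.

\begin{lemma}\label{LemControl}
Let $0<a_1<a_2$ and $n\ge0$. For $\mu\in C_c^\infty(a_1,a_2)$, $\mu\ge0$, consider the transfer matrices of \eqref{ODE} from $r=a_1$ to $r=a_2$, with $p=k^2(1+\mu(r))$, for $k\in\K$ and $0\le l\le n$. The tuples so obtained are dense in $\mathbb G=\SL^{\K\times\{0,\dots,n\}}$.
\end{lemma}

\begin{proof}
Put
\[
\se=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad\sff=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad\sh=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
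\]
We regard the Lie algebra of $\mathbb G$ as the set of combinations of these matrices whose coefficients are functions of $(k,l)$. The system for $(z,z')$ has matrix $\se+(\kappa_l^2-k^2\sigma(s))\sff$, where $\sigma=e^{2s}(1+\mu)$. Fix $\sigma_0\ge a_2^2$ such that $k^2\sigma_0>\kappa_l^2$ for all $(k,l)$, and let $X=\se+(\kappa_l^2-k^2\sigma_0)\sff$.

Let $\mathcal S$ be the set of limits of transfer tuples of step functions $\sigma\ge\sigma_0$ on intervals whose length tends to zero. It is a closed semigroup. It also contains any limit, as $\eps\to0^+$, of products $g_\eps\exp(\eps X)g_\eps'$ with $g_\eps,g_\eps'\in\mathcal S$. It suffices to prove that $\mathcal S=\mathbb G$. Indeed, we can then place such a step function near an interior point of the interval, take $\mu=0$ elsewhere, and mollify $\mu$.

We use twice the following observation. If $\se$ belongs to a Lie subalgebra, the functions $\varphi$ such that $\varphi\sff$ belongs to it are closed under products, since $[[\se,\varphi\sff],\varphi'\sff]=-2\varphi\varphi'\sff$.

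\medskip
\emph{Shears.} We show that $\exp(\alpha_k\sff)\in\mathcal S$ for all $(\alpha_k)\in\R^{\K}$. In $\SL^\K$, consider $Y_1=\se-k^2\sff$ and $Y_2=\se-2k^2\sff$. They generate the whole Lie algebra, because the numbers $k^2$ are distinct and non zero. Each of the two one-parameter groups is relatively compact, so its negative half lies in the closure of its positive half. Hence the semigroup generated by the $\exp(tY_i)$, $t\ge0$, is dense. By Krener's theorem \cite{Kren}, when vector fields generate the whole tangent space by brackets, the set reached in time at most one has non empty interior. So the products of total time at most one contain an open set $\mathcal O$. Multiplying $\mathcal O$ by an element of the semigroup which lies in $\mathcal O^{-1}$, we see that a neighbourhood of the identity consists of products of total time at most some $t_0$.

For large $\omega$, we can thus write $\exp(\omega^{-1}\alpha_k\sff)$ as the transfer tuple of $\se-k^2\hat\sigma\sff$, for a step function $\hat\sigma$ with values in $\{1,2\}$ on an interval of length at most $t_0$. Take $\sigma(s)=\omega^2\hat\sigma(\omega s)$. In the unknowns $(z,z'/\omega)$ and the variable $\omega s$, the system has matrix $\se-k^2\hat\sigma\sff+\omega^{-2}\kappa_l^2\sff$. Its transfer tuple is therefore $\exp(\omega^{-1}\alpha_k\sff)+O(\omega^{-2})$. In the unknowns $(z,z')$, this becomes $\exp(\alpha_k\sff)+O(\omega^{-1})$, on an interval of length $O(\omega^{-1})$.

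\medskip
\emph{The whole group.} For $y>0$, a direct computation gives
\[
\exp\Big(\frac{y-1}{\eps}\sff\Big)\exp(\eps X)\exp\Big(\frac{y^{-1}-1}{\eps}\sff\Big)=\begin{pmatrix}y^{-1}&0\\0&y\end{pmatrix}+O(\eps).
\]
So $\exp(x\sh)\in\mathcal S$ for all real $x$. Conjugate $\exp(\eps X)$ by $\exp(x\sh)$, with $\eps e^{2x}=t$ or $\eps e^{-2x}=t$. We find that $\mathcal S$ contains $\exp(t\se)$ and $\exp(t(\kappa_l^2-k^2\sigma_0)\sff)$ for $t\ge0$. By the Lie product formula, it contains $\exp(tX)$ for $t\ge0$. By relative compactness, it then contains $\exp(tX)$ for all real $t$. The Lie algebra of the closed group $\mathcal S\cap\mathcal S^{-1}$ thus contains $X$, $\sh$ and all the $\alpha_k\sff$. Computing $[\sh,X]$, we see that it contains $\se$ and $\kappa_l^2\sff$. The functions of $k$, together with $\kappa_l^2$, separate the pairs $(k,l)$. Hence this algebra contains every $\varphi(k,l)\sff$, and so it is the whole Lie algebra. Since $\mathbb G$ is connected, $\mathcal S=\mathbb G$.
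\end{proof}

Lemma \ref{LemControl} says nothing about the high degrees, which might resonate in the coating. The next proof rules this out by adjusting one more parameter.

\begin{lemma}\label{LemScreen}
Let $J$ be fixed as above. For every $\eps>0$, there is a radial $\mu_1\in C_c^\infty(\{a<r<r_J\})$, $\mu_1\ge0$, such that the potentials \eqref{DefP} are non resonant and $\|G_{p_k}-\G_k\|_J\le\eps$ for all $k\in\K$.
\end{lemma}

\begin{proof}
Choose $a<a_1<a_2<a_3<r_J$. Let $\chi$ be a smooth radial function, compactly supported in $\{a<r<a_1\}\cup\{a_2<r<a_3\}$, and equal to $1$ on an annulus in each of these two regions. Let $\zeta_-$ and $\zeta_+$ be radial cut-off functions which go from $0$ to $1$ across the inner and the outer annulus respectively. We omit the index $k$ when possible.

Let $(Y_i)$ be a real orthonormal basis of spherical harmonics, with degrees $l_i$. Let $\Phi_i$ be $\phi_{k,l_i}Y_i$, normalized in $L^2(\{a<r<r_J\})$. In this region,
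\[
\G f=\sum_ic_i(f)\Phi_i,\qquad|c_i(f)|\le C\|f\|.
\]
For large $l$, the profile $\phi_{k,l}$ is a Bessel function which behaves like $r^l$. So there is $\gamma'>0$ such that $\|\Phi_i\|_{H^1(\{a<r<a_3\})}\le Ce^{-2\gamma'l_i}$.

Let $\tau\in(0,1)$. From now on, the constants do not depend on $\tau$. Choose $n$ such that $e^{-\gamma'n}\le\tau$. The group $\SL$ acts transitively on $\R^2\setminus\{0\}$. By Lemma \ref{LemControl}, there is thus $\mu\ge0$, supported in $\{a_1<r<a_2\}$, with the following property. For all $k$ and $l_i\le n$, the continuation $\tilde\Phi_i$ of $\Phi_i|_{\{r>a_2\}}$ through the index $1+\mu$ has norm at most $\tau e^{-\gamma'l_i}$ in $H^1(\{a<r<a_1\})$. Define
\[
\Psi_i=\zeta_-\tilde\Phi_i\quad(l_i\le n),\qquad\Psi_i=\zeta_+\Phi_i\quad(l_i>n).
\]
These functions vanish in $B_a$ and equal $\Phi_i$ for $r>a_3$.

Let $p^t$ be the potential \eqref{DefP} with $\mu_1=\mu+t\chi^2$. In $B_{r_J}$, we have
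\[
(\Delta+p^t)\Psi_i=\chi\,\Big(y_i+\frac t\tau\,y_i'\Big),
\]
where $y_i$ is the commutator term produced by $\zeta_\pm$ and $y_i'=\tau k^2\chi\Psi_i$. By construction,
\begin{equation}\label{Residual}
\|y_i\|+\|y_i'\|\le C\tau e^{-\gamma'l_i}.
\end{equation}
Let $w_f$ be equal to $\G f$ in $\Om_J$ and to $\sum_ic_i(f)\Psi_i$ in $B_{r_J}$. Then $-(\Delta+p^t)w_f=f-e_f$, with $e_f=\chi\sum_ic_i(f)(y_i+ty_i'/\tau)$. If $p^t$ is non resonant, it follows that $G_{p^t}f=w_f+G_{p^t}e_f$. For real $f,g\in L^2(\Om_J)$, the symmetry of $G_{p^t}$ gives
\[
\langle(G_{p^t}-\G)f,g\rangle=\langle e_f,w_g\rangle+\langle e_f,G_{p^t}e_g\rangle .
\]
Set $K_t=\chi G_{p^t}\chi$, and let $\mathcal Y$ be the family formed by all the $y_i$ and $y'_i$. For $0<t<\tau$, we deduce from \eqref{Residual} that
\begin{equation}\label{Almost}
\|G_{p^t}-\G\|_J\le C\tau+C\sum_{y,y'\in\mathcal Y}|\langle K_ty,y'\rangle| .
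\end{equation}

We now average in $t$. If $t$ is not real, a solution of the homogeneous Dirichlet problem for $p^t$ vanishes where $\chi\neq0$, hence everywhere. By the analytic Fredholm theorem, the resonant values of $t$ form a discrete set. Fix a real non resonant $t_0$. Then $K_t=(1-(t-t_0)k^2K_{t_0})^{-1}K_{t_0}$, where $K_{t_0}$ is compact and self-adjoint. Therefore
\[
\langle K_ty,y\rangle=k^{-2}\sum_\nu\frac{m_\nu}{t_\nu-t},\qquad t_\nu\in\R,\quad m_\nu\ge0,\quad\sum_\nu m_\nu\le\|y\|^2 .
\]
Boole's identity (see \cite{Loom}) states that, for a finite sum, the set where $|\sum m_\nu/(t_\nu-t)|>\sigma$ has measure $2\sum m_\nu/\sigma$. By Fatou's lemma and polarization, the set where $|\langle K_ty,y'\rangle|>\sigma$ has measure at most $C\|y\|\|y'\|/\sigma$. This implies
\[
\frac1\tau\int_0^\tau|\langle K_ty,y'\rangle|^{1/2}\,dt\le C\tau^{-1/2}\|y\|^{1/2}\|y'\|^{1/2}.
\]
The number of spherical harmonics of degree $l$ grows polynomially, so \eqref{Residual} gives $\sum_{y\in\mathcal Y}\|y\|^{1/2}\le C\tau^{1/2}$. Sum over $y$, $y'$ and $k$. We find some $t\in(0,\tau)$, non resonant for every $k$, such that $\sum|\langle K_ty,y'\rangle|^{1/2}\le C\tau^{1/2}$. For this $t$, the sum in \eqref{Almost} is at most $C\tau$. It remains to take $\tau$ small.
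\end{proof}

\section{Limits to invisibility}\label{SecLimits}

\subsection{The case of infinitely many directions}

Fix $k>0$ and an index $\rho\not\equiv1$. Put $\mu=\rho-1$, and let $B$ be a ball containing its support. On the quadric $\{\zeta\in\Cplx^d\,|\,\zeta\cdot\zeta=k^2\}$, consider the operators
\[
T_\zeta=\Delta+2i\zeta\cdot\nabla+k^2\mu:\ H^2_0(B)\to L^2(B).
\]
Let $\mathcal Z$ be the set of $\zeta$ in the quadric such that $T_\zeta w=-k^2\mu$ has a solution $w_\zeta$. If $\theta$ is a non-scattering direction, then $k\theta\in\mathcal Z$, with $w_{k\theta}=e^{-ik\theta\cdot x}\us$. We show that $\mathcal Z$ is discrete.

The operator $T_\zeta$ is injective by unique continuation. It has closed range, being a compact perturbation of $\Delta$. If $S$ is a left inverse of $T_{\zeta_0}$, then $S_\zeta=(ST_\zeta)^{-1}S$ is a holomorphic left inverse of $T_\zeta$ near $\zeta_0$. There, $\mathcal Z$ is defined by the holomorphic equation $T_\zeta S_\zeta\mu=\mu$, and $w_\zeta=-k^2S_\zeta\mu$. So $\mathcal Z$ is a closed analytic subset of $\Cplx^d$, on which $w_\zeta$ is holomorphic.

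Write $\zeta=\xi+i\eta$ and $v=e^{i\xi\cdot x}w$. Plancherel's formula and Poincar\'e's inequality give
\[
\|(\Delta+2i\zeta\cdot\nabla)w\|=\|(\Delta+k^2+|\eta|^2-2\eta\cdot\nabla)v\|\ge2\|\eta\cdot\nabla v\|\ge c|\eta|\,\|w\| .
\]
Since $|\xi|^2=k^2+|\eta|^2$, it follows that $w_\zeta\to0$ in $L^2(B)$ as $|\zeta|\to\infty$ in $\mathcal Z$. Suppose that $\mathcal Z$ has an irreducible component of positive dimension. Such a component is unbounded, and a holomorphic function on it whose modulus attains a maximum is constant \cite{Chir}. Applying this to $\langle w_\zeta,g\rangle$, for $g\in L^2(B)$, we get $w_\zeta=0$ on the component. Then $\mu=0$, which is a contradiction.

Hence the non-scattering directions form a finite set. This set is symmetric, as we see by conjugating the total field. Conversely, let $\Theta=-\Theta$ be a finite subset of $\Sph$. Let $\Phi$ be a real fundamental solution of $\Delta+k^2$, and set
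\[
\psi(\theta)=\prod_{\theta'\in\Theta}\big(1-(\theta\cdot\theta')^2\big),\qquad y=\psi\big(\nabla/(ik)\big)\Phi .
\]
As $\psi$ is even, $y$ is real and $\W(e^{ik\theta\cdot x},y)=\psi(\theta)$. The space spanned by $y$ and by the functions $\cos(k\theta\cdot x)$, $\sin(k\theta\cdot x)$, $\theta\in\Theta$, is thus flux-free. Apply Proposition \ref{PropGeneral} to it, with $\rho_0=2$. The directions of $\Theta$ are non-scattering. If $\theta$ is any non-scattering direction, then both $e^{ik\theta\cdot x}$ and $y$ are exterior parts of solutions in $\R^d$. Their flux $\psi(\theta)$ must vanish, so $\theta\in\Theta$. Since translations do not affect non-scattering directions, we have obtained a characterization.

\begin{proposition}\label{PropFinite}
Let $k>0$ and let $\mathcal D\subset\R^d$ be a non empty open set. A set $\Theta\subset\Sph$ is the set of non-scattering directions of some index $\rho\not\equiv1$, with $\rho-1$ supported in $\mathcal D$, if and only if $\Theta$ is finite and $\Theta=-\Theta$. The index can then be taken bounded below by $1/2$.
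\end{proposition}

\subsection{The case of two wavenumbers}

Proposition \ref{PropPert} cannot be extended to two wavenumbers. The reason is a monotonicity in frequency, similar in spirit to the one behind the bounds on passive cloaking of \cite{CaMi}.

\begin{proposition}\label{PropTwo}
Let $B$ be a ball and let $\lambda_1$ be its first Dirichlet eigenvalue. Let $\rho\not\equiv1$ be an index with $\rho-1$ supported in $\overline B$, and assume that $\rho\le\rho_+$ in $\R^d$. Then a given direction $\theta$ is non-scattering for at most one $k>0$ such that $k^2\rho_+<\lambda_1$.
\end{proposition}

\begin{proof}
Put $\mu=\rho-1$ and consider, with Dirichlet conditions in $B$, the operator
\[
H_k=-\Delta-2ik\theta\cdot\nabla-k^2\mu=(-i\nabla+k\theta)^2-k^2\rho .
\]
It is self-adjoint, and it is positive for $k^2\rho_+<\lambda_1$. Set $z_k=H_k^{-1}\mu\neq0$ and $\varphi(k)=k^2\langle z_k,\mu\rangle$. If $\theta$ is non-scattering at $k$, then $z_k=k^{-2}e^{-ik\theta\cdot x}\us\in H_0^2(B)$. Integrating $H_kz_k=\mu$ over $B$, we obtain $\varphi(k)=-\int\mu$, a value which does not depend on $k$. On the other hand, $\varphi'(k)=k\langle(2H_k-k\,\partial_kH_k)z_k,z_k\rangle$, and
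\[
2H_k-k\,\partial_kH_k=-\Delta+(-i\nabla+k\theta)^2-k^2\ge2\lambda_1-k^2>0,
\]
because $\rho_+\ge1$. So $\varphi$ is strictly increasing.
\end{proof}

In particular, suppose that one direction is used at two wavenumbers $k_1<k_2$ in Proposition \ref{PropMain}(i). Then any non trivial invisible index satisfies $\sup\rho\ge\lambda_1(B_b)/k_2^2$, which is large when $b$ is small.

\subsection{Open questions}

Our construction gives no useful upper bound on the coating. How must $\sup\rho$ grow with the number of incident waves when the hidden inclusion is fixed? Can one bound the number of non-scattering directions in Proposition \ref{PropFinite} in terms of a quantitative distance from $\rho$ to $1$? Finally, \cite{BCN} also proves, under sign conditions on the contrast, that the relative scattering matrix is singular only for a discrete set of wavenumbers. Proposition \ref{PropMain} shows that this matrix can vanish on any prescribed finite set, but we do not know whether discreteness holds for every index $\rho\not\equiv1$.

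\begin{thebibliography}{99}\small

\bibitem{AiMo} M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.}, 157:245--278, 1993.

\bibitem{ASS} G.S. Alberti, S. Sanna and M. Santacesaria. Inverse problems with a single random experiment. arXiv:2612.13517.

\bibitem{AlSa} G.S. Alberti and M. Santacesaria. Calder\'on's inverse problem with a finite number of measurements. \emph{Forum Math. Sigma}, 7:e35, 2019.

\bibitem{AKLL} H. Ammari, H. Kang, H. Lee and M. Lim. Enhancement of near-cloaking. Part II: the Helmholtz equation. \emph{Comm. Math. Phys.}, 317:485--502, 2013.

\bibitem{Aron} N. Aronszajn. A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order. \emph{J. Math. Pures Appl.}, 36:235--249, 1957.

\bibitem{BPS} E. Bl{\aa}sten, L. P\"aiv\"arinta and J. Sylvester. Corners always scatter. \emph{Comm. Math. Phys.}, 331:725--753, 2014.

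\bibitem{BCN} A.-S. Bonnet-Ben Dhia, L. Chesnel and S.A. Nazarov. Non-scattering wavenumbers and far field invisibility for a finite set of incident/scattering directions. \emph{Inverse Problems}, 31:045006, 2015. arXiv:1410.8382.

\bibitem{Bukh} A.L. Bukhgeim. Recovering a potential from Cauchy data in the two-dimensional case. \emph{J. Inverse Ill-Posed Probl.}, 16:19--33, 2008.

\bibitem{CaVo} F. Cakoni and M.S. Vogelius. Singularities almost always scatter: regularity results for non-scattering inhomogeneities. arXiv:2104.05058.

\bibitem{CaVoSurvey} F. Cakoni and M.S. Vogelius. Transmission eigenvalues and non-scattering. arXiv:2602.06250.

\bibitem{CaMi} M. Cassier and G.W. Milton. Bounds on Herglotz functions and fundamental limits of broadband passive quasistatic cloaking. \emph{J. Math. Phys.}, 58:071504, 2017.

\bibitem{CHLX} L. Chesnel, H. Haddar, H. Li and J. Xiao. Examples of non-scattering inhomogeneities. arXiv:2406.17527.

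\bibitem{CHS} L. Chesnel, N. Hyv\"onen and S. Staboulis. Construction of invisible conductivity perturbations for the point electrode model in electrical impedance tomography. \emph{SIAM J. Appl. Math.}, 75:2093--2109, 2015.

\bibitem{Chir} E.M. Chirka. \emph{Complex analytic sets}. Kluwer, 1989.

\bibitem{CoKr} D. Colton and R. Kress. \emph{Inverse acoustic and electromagnetic scattering theory}. Springer, third edition, 2013.

\bibitem{GKLU} A. Greenleaf, Y. Kurylev, M. Lassas and G. Uhlmann. Approximate quantum and acoustic cloaking. \emph{J. Spectr. Theory}, 1:27--80, 2011.

\bibitem{HoVo1} N. Hovsepyan and M.S. Vogelius. Scattering of plane waves. arXiv:2509.19716.

\bibitem{HoVo2} N. Hovsepyan and M.S. Vogelius. Scattering of plane waves and a modified Pompeiu criterion. arXiv:2610.30329.

\bibitem{JuSu} V. Jurdjevic and H.J. Sussmann. Control systems on Lie groups. \emph{J. Differential Equations}, 12:313--329, 1972.

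\bibitem{KHP} C.G. King, S.A.R. Horsley and T.G. Philbin. Designing scattering-free isotropic index profiles using phase-amplitude equations. arXiv:1802.02236.

\bibitem{Kren} A.J. Krener. A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems. \emph{SIAM J. Control}, 12:43--52, 1974.

\bibitem{Loom} L.H. Loomis. A note on the Hilbert transform. \emph{Bull. Amer. Math. Soc.}, 52:1082--1086, 1946.

\bibitem{LoMo} F. Loran and A. Mostafazadeh. Perfect broadband invisibility in isotropic media with gain and loss. arXiv:1705.00500.

\bibitem{Nach} A.I. Nachman. Reconstructions from boundary measurements. \emph{Ann. of Math.}, 128:531--576, 1988.

\bibitem{Nash} J. Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.}, 60:383--396, 1954.

\bibitem{SaSh} M. Salo and H. Shahgholian. Free boundary methods and non-scattering phenomena. \emph{Res. Math. Sci.}, 8:58, 2021.

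\bibitem{SyUh} J. Sylvester and G. Uhlmann. A global uniqueness theorem for an inverse boundary value problem. \emph{Ann. of Math.}, 125:153--169, 1987.

\end{thebibliography}
\end{document}
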